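\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{notation}{Notation}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fv}{\mathfrak v}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fz}{\mathfrak z}
\newcommand{\fl}{\mathfrak l}
\newcommand{\cD}{\mathcal D}
\newcommand{\cR}{\mathcal R}
\newcommand{\cW}{\mathcal W}
\newcommand{\cG}{\mathcal G}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\SL}{\mathrm{SL}}
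\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\im}{Im}
\title[Partially hyperbolic lattice actions without quasi-isometry]{Partially hyperbolic lattice actions on nilmanifolds without quasi-isometric foliations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a smooth action of a higher rank lattice on a compact nilmanifold is smoothly conjugate to an affine action, provided that some element is partially hyperbolic with center of dimension at most $2$ and the linear part of some element is hyperbolic modulo a central line. We assume nothing about the geometry of the invariant foliations, about lifts to the universal cover, or about invariant measures. This extends theorems of Lee and Sandfeldt \cite{LS}. The statement is false for center dimension $3$.
\end{abstract}

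\maketitle
\tableofcontents

\section{Introduction}

By a \textbf{higher rank lattice} we mean a lattice $\Gamma$ in a connected semisimple Lie group $G$ with finite center, all of whose simple factors have $\R$-rank at least $2$. The linear representations of $\Gamma$ are described by \textbf{Margulis' superrigidity} \cite{Ma}, and the \textbf{Zimmer program} asks for a comparable description of its smooth actions. Actions with some uniform hyperbolicity are expected to be algebraic, see \cite[Conjecture 5]{Go} and \cite[Question 1.1]{LS}. On nilmanifolds the problem reads as follows.

\begin{question}\label{Q}
{\it Suppose that a smooth action of a higher rank lattice on a compact nilmanifold contains a partially hyperbolic diffeomorphism with $1$-dimensional center. Is it smoothly conjugate to an affine action?}
\end{question}

For actions that contain an Anosov element and lift to the universal cover, global rigidity is due to Brown, Rodriguez Hertz and Wang \cite{BRHW17}. Fisher and Margulis \cite{FM} proved local rigidity of all affine actions. With an invariant volume there are results on general manifolds, by Lee \cite{Lee} in certain dimensions, by Damjanovi\'c, Spatzier, Vinhage and Xu \cite{DSVX} for totally partially hyperbolic actions, and by Lee and Maldonado \cite{LM} for Anosov actions.

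The closest work is that of Lee and Sandfeldt \cite[Theorems 1.2 and 1.4]{LS}. They answer Question \ref{Q} on nilmanifolds with $1$-dimensional derived group, and on $\T^{d+1}$ when the action on homology lies in ${\rm GL}(d,\Z)\times1$. They make two further assumptions. The action must lift to the universal cover, and the (absolutely) partially hyperbolic element must be \textbf{QI}, meaning that its stable and unstable leaves are quasi-isometrically embedded in the universal cover. By \cite[Theorem 1.1]{Sa}, the QI-condition yields a circle fibration over a hyperbolic toral automorphism, and their proof starts from this fibration. They raise the possibility of removing the QI-condition \cite[Remark 1.6]{LS}.

In this paper we keep only the homotopical consequence of the QI-condition, and we construct the fibration from the action of the whole lattice. The argument needs no lift, applies to nilmanifolds of any step, and allows a larger center.

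\begin{notation}\label{nota}
$\Gamma\le G$ is a higher rank lattice, and $n(G)\ge3$ is the least dimension of a non-trivial real representation of the Lie algebra $\fg$ of $G$. We denote by $M=N/\Lambda$ a compact nilmanifold, by $\fn$ the Lie algebra of $N$, and by $\alpha:\Gamma\to{\rm Diff}^\infty(M)$ an action.
\end{notation}

\subsection{Main theorems}
A homeomorphism of $M$ induces an automorphism of $\Lambda$, and hence of $\fn$, called its \textbf{linear part}. It is defined up to inner automorphisms, which do not affect the conditions below. Partial hyperbolicity is meant in the pointwise sense (Section \ref{S:PH}).

\begin{theorem}\label{T:main}
Let $G$, $\Gamma$, $M$ and $\alpha$ be as in Notation \ref{nota}. Assume that
\begin{enumerate}[label=(\roman*)]
\item for some $\gamma_0\in\Gamma$ the diffeomorphism $\alpha(\gamma_0)$ is partially hyperbolic with $\dim E^c<n(G)$ (for instance $\dim E^c\le2$), and
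\item for some $\gamma_1\in\Gamma$ the linear part of $\alpha(\gamma_1)$ has at most one eigenvalue of modulus $1$, counted with multiplicity, and the corresponding eigenvector, if there is one, is central in $\fn$.
\end{enumerate}
Then $\alpha$ is $C^\infty$ conjugate to an action by affine maps, in which a finite index subgroup acts by automorphisms.
\end{theorem}

On the manifolds considered in \cite{LS} we obtain an exact criterion.

\begin{theorem}\label{T:iff}
Assume that $\dim[N,N]\le1$ and that $f=\alpha(\gamma_0)$ is partially hyperbolic with $1$-dimensional center. Then $\alpha$ is $C^\infty$ conjugate to an affine action if and only if the linear part of $f$ has at most one eigenvalue of modulus $1$.
\end{theorem}

The bound in (i) cannot be improved. The next statement is a simple consequence of a construction of Fisher and Melnick \cite{FMe}.

\begin{theorem}\label{T:sharp}
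Let $n\ge3$ and $G=\SL(n,\R)^2$, so that $n(G)=n$. There is a smooth action of $\SL(n,\Z)^2$ on $\T^{2n}$ that satisfies {\rm(ii)}, contains a QI partially hyperbolic element with $\dim E^c=n$, and is not topologically conjugate to an affine action.
\end{theorem}

\begin{remark}
The assumptions of either theorem of \cite{LS} imply (ii) with $\gamma_1=\gamma_0$, see \cite[Section 2.5]{LS}. Theorem \ref{T:main} also covers homotopy classes with no invariant circle fibration, such as that of ${\rm SO}(2,3;\Z)$ acting on $\T^5$.
\end{remark}

\begin{remark}
We do not answer Question \ref{Q} completely. We do not know whether partial hyperbolicity with $1$-dimensional center forces the bound on eigenvalues in (ii). By Theorem \ref{T:iff}, this is all that remains when $\dim[N,N]\le1$. On other nilmanifolds the case of a non-central neutral eigenvector is also left open.
\end{remark}

The proof has five steps.
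\begin{enumerate}
\item In Section \ref{S:top} we build a semiconjugacy $\Phi:M\to Y$ onto an affine action with $\dim M-\dim Y\le1$. As in \cite{BRHW17}, we work weight by weight on the suspension.
\item In Section \ref{S:meas} we prove that Cartan-invariant measures above the Haar measure are $G$-invariant. Such measures were studied for abelian actions in \cite{KK}. We adapt the commutator idea of Einsiedler and Katok \cite{EK} and then count dimensions, in the spirit of \cite{BRHW22}.
\item In Section \ref{S:generic} we deduce that $\Phi$ is a submersion over an open subset of $Y$. The Sobolev estimate used there is related to the coexpansion estimates of DeWitt and Dolgopyat \cite{DD}.
\item In Section \ref{S:fib}, the only place where (i) is used, we show that $\Phi$ is a submersion everywhere. We use linear combinations of conjugates of a dynamical projection. Such projections also appear in \cite{LM}.
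\item In Section \ref{S:center} we linearize the action along the fibers.
\end{enumerate}

\section{Preliminaries and reductions}

\subsection{Partial hyperbolicity and affine maps}\label{S:PH}
A diffeomorphism $f$ is \textbf{partially hyperbolic} if there are a continuous invariant splitting $TM=E^s\oplus E^c\oplus E^u$, with $E^s,E^u\ne0$, and $l\ge1$ such that $Df^l$ contracts $E^s$, expands $E^u$, and satisfies $|Df^lv^s|<|Df^lv^c|<|Df^lv^u|$ for all unit vectors $v^\sigma\in E^\sigma(x)$. The splitting is H\"older, and $E^s$, $E^u$ are tangent to continuous foliations $W^s$, $W^u$ with smooth leaves.

An \textbf{affine map} of a nilmanifold is an automorphism followed by a left translation. We trivialize tangent bundles by right-invariant vector fields. The derivative of an affine map is then a constant automorphism of the Lie algebra.

\subsection{Representations and the return cocycle}
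We replace $G$ by a finite cover to which all finite-dimensional representations of $\fg$ integrate, and $\Gamma$ by its preimage.

\begin{theorem}[{Margulis \cite[Chapter IX]{Ma}}]\label{T:Mar}
Let $\rho$ be a finite-dimensional real representation of $\Gamma$. After passing to a finite index subgroup, there are a compact connected Lie group $K$ and a homomorphism $\kappa:\Gamma\to K$ with dense image such that $\rho$ extends, along $\gamma\mapsto(\gamma,\kappa(\gamma))$, to a continuous representation of $\hat G=G\times K$. Moreover $\rho(\Gamma)$ is Zariski dense in $\rho(\hat G)$.
\end{theorem}

In particular $\rho$ is completely reducible. We call $\rho$ \textbf{unbounded} if no non-zero vector has a bounded orbit or, equivalently, if no non-zero vector is fixed by $G$.

\begin{theorem}[Ghys \cite{Gh}, Burger--Monod \cite{BM}]\label{T:Ghys}
Every $C^1$ action of a higher rank lattice on a circle has finite image.
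\end{theorem}

Let $A\le G$ be a maximal connected $\R$-split torus. We regard roots and weights as homomorphisms $A\to\R$ and fix a positive Weyl chamber. We will use the following fact:
\begin{equation}\label{E:roots}
\text{the root spaces $\fg_\beta$ with $\beta$ outside any given line generate $\fg$.}
\end{equation}
Indeed, the subalgebra they generate is normalized by $\fg_0$ and by the remaining root spaces. It is therefore an ideal, and it meets each simple factor because the factors have rank at least $2$.

Write $|g|$ for the distance from $g\in G$ to $e$ in a right-invariant metric, and $|\gamma|$ for word length in $\Gamma$. Let $\cD\subset G$ be a Dirichlet domain for $G/\Gamma$, with Haar probability measure $dg$. Its boundary is null. The \textbf{return cocycle} is defined by $hg\in\cD\,\cR(h,g)$ for $h\in G$ and $g\in\cD$. By \cite{LMR}, see also \cite[Section 2]{BRHW22},
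\begin{equation}\label{E:int}
|\cR(h,g)|\le C(1+|h|+|g|),\qquad \int_\cD|g|\,dg<\infty .
\end{equation}

\subsection{Homogeneous dynamics}
We often use the \textbf{Mautner phenomenon}: in a unitary representation, a vector fixed by $a$ is fixed by all elements contracted or expanded by conjugation with $a$.

\begin{theorem}\label{T:hom}
Let $X$ be the quotient of a connected Lie group containing $G$ by a lattice, and let $z\in X$.
\begin{enumerate}[label=(\alph*)]
\item {\rm(Ratner \cite{Ra})} The set $\overline{Gz}$ is an orbit of a closed connected subgroup containing $G$. It carries a homogeneous probability measure $m_z$, which is $G$-ergodic.
\item {\rm(Shah \cite{Sh})} Let $a\in A$ be regular and let $\sigma$ be an absolutely continuous probability measure on $G$. The image of $\sigma$ under $g\mapsto a^ngz$ tends to $m_z$.
\item {\rm(Mozes--Shah \cite{MS})} If $Gz$ is dense, $z_j\to z$, and $(m_{z_j})$ is tight, then $m_{z_j}\to m_z$.
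\end{enumerate}
\end{theorem}

\subsection{The base nilmanifold}
From now on $\alpha$ is as in Theorem \ref{T:main}. Linear parts define representations of $\Gamma$ on the center $\fz$ of $\fn$ and on the lower central quotients of $\fn/\fz$. By (ii), the latter are unbounded, and the space $\fc\subset\fz$ of vectors with bounded orbit has dimension at most $1$. It is rational, being the fixed space of a subgroup of index at most $2$. Put
\[
\fv=\fn/\fc,\qquad \bar N=N/\exp\fc,\qquad Y=\bar N/\bar\Lambda ,
\]
where $\bar\Lambda$ is the image of $\Lambda$, and let $\pi:M\to Y$ be the projection. By complete reducibility, the representations of $\Gamma$ on the lower central quotients $V_i=\fv_i/\fv_{i+1}$ are unbounded.

\section{Topological rigidity on the base}\label{S:top}

In this section we construct the semiconjugacy without lifting the action. The $V_i$ may have zero weights, so we cannot quote \cite{BRHW17}.

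\subsection{A fixed point lemma}

\begin{lemma}\label{L:H1}
Let $\Gamma$ act by linear isometries on a separable Banach space $B$, and let $V$ be an unbounded representation. Then every affine action with linear part $B\otimes V$ has a fixed point.
\end{lemma}

\begin{proof}
The claim is that $H^1(\Gamma,B\otimes V)=0$. We may pass to a finite index subgroup, complexify, decompose $V$, and absorb the representation of $K$ into $B$. Thus $\Gamma$ acts affinely on $\Hom(W,B)$, where $W$ is a non-trivial irreducible representation of $G$. Let $\varpi\neq0$ be its highest restricted weight and $E$ the weight space of $\varpi$.

Define $F:G\to\Hom(W,B)$ by $F=\gamma\cdot0$ on $\gamma\cD^{-1}$. The function $\delta(g,h)=\|(F(gh)-F(g))\circ g\|$ is left $\Gamma$-invariant in $g$. By \eqref{E:int}, the supremum of $\log^+\delta(g,h)$ over $h$ in a compact set is integrable on $\Gamma\backslash G$.

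Let $a$ lie in the closed positive chamber, with $\varpi(a)>0$. Its top eigenspace $E_a\supset E$ in $W$ is invariant under the parabolic group $P_a=\{p:(a^{-n}pa^n)_{n\ge0}\text{ is bounded}\}$. For $\ell\in E_a$,
\[
\|F(ga^nh)(g\ell)-F(ga^n)(g\ell)\|\le\delta(ga^n,h)\,e^{-n\varpi(a)}|\ell| .
\]
For almost every $g$ we have $\delta(ga^n,h)\le e^{o(n)}$, uniformly for bounded $h$. Hence $T_a(g,\ell)=\lim_nF(ga^n)(g\ell)$ exists, and
\[
T_a(gp,\ell)=T_a(g,p\ell)\qquad(p\in P_a,\ \ell\in E_a).
\]
Fix $a_0$ in the open chamber and put $f_\ell(g)=T_{a_0}(g,\ell)$ for $\ell\in E$. The function $\|T_a(g,\ell)-f_\ell(g)\|$ descends to $\Gamma\backslash G$ and is multiplied by $e^{\varpi(a_0)}$ under $g\mapsto ga_0$. By Poincar\'e recurrence it vanishes.

For each simple root $\beta$ we can choose $a$ as above with $\beta(a)=0$. Indeed, $\varpi$ is positive on all fundamental coweights of some simple factor, and there are at least two of these. Let $P_\beta$ be the identity component of $P_a$. The right $P_\beta$-translates of the functions $f_\ell$ then span a finite-dimensional space.

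Next we show that $|f|(g)=\sup_{|\ell|=1}\|f_\ell(g)\|$ is locally essentially bounded. The $P_\beta$ generate $G$. So there are bounded open sets $\Omega_i\subset P_{\beta_i}$, $1\le i\le r$, such that the product map is a submersion on the closure of $\prod\Omega_i$. For $b\in B^*$ the function $p\mapsto b(f_\ell(gp))$ lies in a fixed finite-dimensional space of analytic functions on $P_{\beta_i}$. Hence $|f|(gp)\ge|f|(g)/C$ for at least half of the $p\in\Omega_i$. Iterating, if $|f|(g)>C^rR$ then $\{|f|>R\}$ meets $g\Omega_1\cdots\Omega_r$ in a set whose Haar measure is bounded below. For $g$ in a compact set and $R$ large this is impossible.

So the $f_\ell$ are $B$-valued distributions. Let $\mathcal M$ be the $\fg$-module they generate under right differentiation. By the Poincar\'e--Birkhoff--Witt theorem, $\mathcal M$ is a sum of finite-dimensional weight spaces with weights at most $\varpi$. It is locally finite for the Lie algebra of each $P_\beta$, so its set of weights is invariant under the simple reflections. Therefore $\dim\mathcal M<\infty$.

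The submodule of $W\oplus\mathcal M$ generated by $\{(\ell,f_\ell):\ell\in E\}$ has this graph as its $\varpi$-weight space. The kernel of its projection to $W$ is a direct summand without the weight $\varpi$, and hence is zero. Thus $\ell\mapsto f_\ell$ extends to a $\fg$-homomorphism on $W$. This means that $f_\ell(g)=T(g\ell)$ for some $T\in\Hom(W,B)$. Finally, $F(\gamma g)=\gamma\cdot F(g)$ gives $\gamma\cdot T=T$.
\end{proof}

\subsection{The semiconjugacy}

\begin{theorem}\label{T:semi}
There are an affine action $\alpha_0$ of $\Gamma$ on $Y$ and a H\"older surjection $\Phi:M\to Y$, homotopic to $\pi$, such that $\Phi\circ\alpha(\gamma)=\alpha_0(\gamma)\circ\Phi$ for all $\gamma\in\Gamma$.
\end{theorem}

\begin{proof}
Let $\mathcal H_i$ be the set of continuous maps $H:N\to\bar N/\exp\fv_{i+1}$ with $H(x\lambda)=H(x)\lambda$ for $\lambda\in\Lambda$, taken modulo left translations. Let $\tilde\gamma$ be any lift of $\alpha(\gamma)$ to $N$, with induced automorphism $\tilde\gamma_*$. Changing the lift changes $\tilde\gamma_*\circ H\circ\tilde\gamma^{-1}$ by a left translation, so this formula defines an action of $\Gamma$ on $\mathcal H_i$.

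The map $\mathcal H_i\to\mathcal H_{i-1}$ is onto. Its fiber over a fixed point is an affine $\Gamma$-space with linear part $(C(M)/\R)\otimes V_i$. By Lemma \ref{L:H1} and induction, each $\mathcal H_i$ has a fixed point. At the last step we get $H:N\to\bar N$ with $H\circ\tilde\gamma=z_{\tilde\gamma}\cdot(\tilde\gamma_*\circ H)$ for constants $z_{\tilde\gamma}\in\bar N$. This defines $\Phi$ and $\alpha_0$. The composition of $H$ with a continuous section of $N\to\bar N$ is at bounded distance from the identity, so it is onto.

Let $\rho:\Gamma\to{\rm Aut}(\fv)$ be the derivative of $\alpha_0$. It is unbounded, so there is a finite subset of $\Gamma$ such that each $v\in\fv$ is at least doubled in norm by one of its elements. If $d(\Phi x,\Phi x')=t>0$ is small, then some $\gamma$ with $|\gamma|\le C\log(1/t)$ moves $\Phi x$ and $\Phi x'$ a definite distance apart. By uniform continuity it does the same to $x$ and $x'$. Hence $d(x,x')\ge t^{C'}$.
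\end{proof}

\begin{lemma}\label{L:finite}
An affine action of $\Gamma$ on a nilmanifold whose derivative is an unbounded representation has a finite orbit.
\end{lemma}

\begin{proof}
By induction on the step, passing to finite index subgroups, it suffices to treat a torus $\T^d$. The cocycles $Z^1(\Gamma,\T^d)$ form a compact abelian Lie group. Its Lie algebra consists of coboundaries, by Lemma \ref{L:H1} with $B=\R$. So a multiple of the translation cocycle is a coboundary. After a change of origin, this cocycle takes values in a finite subgroup of $\T^d$ invariant under all automorphisms.
\end{proof}

\subsection{Suspensions}
Until the end of Section \ref{S:fib} we replace $\Gamma$ by a finite index subgroup for which Theorem \ref{T:Mar} applies to $\rho$, and $\gamma_0,\gamma_1$ by powers. Let $\hat M=(\hat G\times M)/\Gamma$, where $[g\gamma,x]=[g,\alpha(\gamma)x]$, and define $\hat Y$ in the same way. The map $\Phi$ induces a $G$-equivariant map $\hat\Phi:\hat M\to\hat Y$.

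The group $L=\hat G\ltimes\bar N$, with Lie algebra $\fl$, acts transitively on $\hat Y$, where $n[g,y]=[g,\rho(g)^{-1}(n)y]$ for $n\in\bar N$. The stabilizers are lattices. Let $m$ be the Haar probability measure on $\hat Y$. The non-zero weight spaces generate $\fv$ as a $G$-module, and $\kappa(\Gamma)$ is dense in $K$. So $m$ is ergodic for $G$ and for $A$, by the Mautner phenomenon.

\begin{lemma}\label{L:count}
The action $\alpha_0$ has only countably many orbit closures.
\end{lemma}

\begin{proof}
The subgroup attached to $\overline{G[e,y]}$ by Theorem \ref{T:hom}(a) projects onto $\hat G$. It contains $K$, since the Lie algebra of $K$ is the centralizer of $G$ in $\fl$. So it equals $\hat G\ltimes N'$ with $N'$ connected, and $\overline{\Gamma y}$ is a finite union of compact $N'$-orbits permuted transitively by $\Gamma$. These contain points with finite $\Gamma$-orbit, by Lemma \ref{L:finite}. There are countably many such points in $Y$, because finite index subgroups have isolated fixed points. Through each point pass only countably many compact orbits of connected subgroups of $\bar N$.
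\end{proof}

\section{Measure rigidity}\label{S:meas}

The goal of this section is the following theorem.

\begin{theorem}\label{T:meas}
Every $A$-invariant probability measure $\mu$ on $\hat M$ with $\hat\Phi_*\mu=m$ is $G$-invariant.
\end{theorem}

Since $m$ is $A$-ergodic, we may assume that $\mu$ is $A$-ergodic. We call $a\in A$ \textbf{generic} if it is ergodic for $\mu$ and no non-zero Lyapunov functional of $\mu$ or weight of $\fl$ vanishes at $a$. Almost every $a$ is generic \cite{PS}.

\subsection{Stable manifolds and displacements}
Near $[g,x]$, with $g\in\cD\times K$, use the chart $(h,x')\mapsto[hg,x']$. In these charts $a\in A$ acts by conjugation on $h$, and by $\alpha$ of the return cocycle on $x'$. By \eqref{E:int}, the sizes of the charts, all $C^r$ norms of these maps, and the H\"older constants of $\hat\Phi$ are tempered, that is, subexponential along almost every orbit. So smooth ergodic theory applies as on a compact manifold, see \cite[Section 2]{BRHW22} and \cite{BRHW23}. We use the following facts.

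\begin{enumerate}[label=(P\arabic*)]
\item Stable manifolds $W^s_a(x)$, and local intersections of finitely many of them, are $C^\infty$ manifolds depending measurably on $x$. Strong stable manifolds form a $C^\infty$ foliation of each stable manifold. For a ray $\lambda$ of functionals, $W^\lambda(x)$ denotes the coarse Lyapunov manifold, which is tangent to the sum of the Oseledets spaces with functional in $\lambda$.
\item (\cite{LY,BRHW23}) Let $a$ be generic. There is a measurable partition $\xi\le a^{-1}\xi$, with bounded atoms subordinate to $W^u_a$, such that $H(a^{-1}\xi\mid\xi)=h_\mu(a)$. The entropy $h_\mu(a)$ is at most the sum of the positive exponents. In case of equality, the conditional measures $\mu^\xi_x$ are absolutely continuous on unstable manifolds.
\item (\cite[Theorems 2.3 and 2.5]{KS}) Let $\lambda(a)<0$ and let $-w_1,\dots,-w_q$ be the exponents of $a$ along $W^\lambda$. Give the $i$-th variable on $\R^q$ the weight $w_i$. Let $\cG$ be the Lie group of polynomial diffeomorphisms $\phi$ of $\R^q$ such that the $i$-th components of $\phi^{\pm1}$ have weighted degree at most $w_i$. It does not depend on $a$. There is a measurable family of smooth coordinates $(W^\lambda(x),x)\cong(\R^q,0)$ in which $A$ acts by elements of $\cG$ with tempered coefficients.
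\end{enumerate}

In the coordinates of (P3),
\begin{equation}\label{E:nf}
a^n|_{W^\lambda(x)}=Q_n\circ\delta_n,\qquad\delta_n={\rm diag}(e^{-nw_i}),
\end{equation}
where the coefficients of $Q_n^{\pm1}$ are at most $e^{o(n)}$. To see this, write each step as a block diagonal linear map times a unipotent element of $\cG$, and move the linear maps to the right. This leaves a product of $n$ elements of a fixed unipotent group, each with coefficients at most $e^{o(n)}$.

Let $L^s_a$, $L^u_a$ and $L^\lambda$ be the stable, unstable and coarse subgroups of $L$. They are simply connected and nilpotent. By recurrence, $L^s_a$ acts freely at almost every point of $\hat Y$. Since $\hat\Phi$ is H\"older with tempered constants, for almost every $x$ there is a unique continuous \textbf{displacement map}
\[
\Delta_x:W^s_a(x)\to L^s_a,\qquad\hat\Phi(z)=\Delta_x(z)\hat\Phi(x).
\]
It is $A$-equivariant, and $\Delta_x(w)=\Delta_z(w)\Delta_x(z)$. For $z$ near $x$, $\Delta_x(z)$ is the unique small element of $L$ taking $\hat\Phi(x)$ to $\hat\Phi(z)$, so it does not depend on $a$. In particular $\Delta_x(W^\lambda(x))\subset L^\lambda$.

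\begin{lemma}\label{L:dense}
Let $a$ be generic and let $X'\subset\hat M$ be conull. For almost every $x$, the set $\Delta_x(W^s_a(x)\cap X')$ is Zariski dense in $L^s_a$.
\end{lemma}

\begin{proof}
We prove the equivalent statement for unstable manifolds. The entropy of $a$ on $(\hat Y,m)$ is $h=\log\det({\rm Ad}\,a|_{\fl^u_a})$, see \cite{MT}. Let $\cQ$ be a finite partition of $\hat Y$ with null boundaries, pulled back to $\hat M$, and write $\cQ^n=\bigvee_{0\le j<n}a^{-j}\cQ$. As $H(a^{-1}\xi\mid\xi)<\infty$, there is a countable partition $\cP\ge\cQ$ of finite entropy with $a^{-1}\xi\le\xi\vee\cP$, see \cite{Ro}. Then $H(\cP^n\mid\xi)\ge nh_\mu(a)$. By monotonicity of mutual information,
\begin{equation}\label{E:info}
H(\cQ^n)-H(\cQ^n\mid\xi)\le H(\cP^n)-H(\cP^n\mid\xi)=o(n).
\end{equation}

Suppose the lemma fails. Then $(\Delta_x)_*\mu^\xi_x$ is carried by a bounded part of a proper subvariety for a positive measure set of $x$. This property passes from $x$ to $ax$, so it holds almost everywhere.

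Let $B$ be a small ball in $L^u_a$. The sets $a^{-n}Ba^n$ have volume comparable to $e^{-nh}$ and diameter $O(e^{-cn})$, where $c>0$ depends only on $a$. The $t$-neighborhood of a bounded part of a proper subvariety has volume $O(t)$. Hence $O(e^{n(h-c)})$ right translates of $a^{-n}Ba^n$ cover it.

Two points with displacements in the same translate can have different $\cQ$-names only at times $j<n$ when their images in $\hat Y$ are close to $\partial\cQ$. For typical points, the frequency of such times tends to $0$ with the radius of $B$. Thus $\limsup\frac1nH_{\mu^\xi_x}(\cQ^n)\le h-c$ almost everywhere. Integrating and using \eqref{E:info}, we get $h_m(a,\cQ)\le h-c$ for every $\cQ$, a contradiction.
\end{proof}

\subsection{Symmetries of coarse Lyapunov manifolds}
Fix a ray $\lambda$ with $L^\lambda$ non-trivial. Using the coordinates of (P3), put
\[
S_x=\{(\phi,t)\in\cG\times L^\lambda:\ \Delta_x(\phi v)=\Delta_x(v)t^{-1}\text{ for all }v\in W^\lambda(x)\}.
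\]
This is a measurable $A$-equivariant family of closed subgroups. Let $T_x\subset L^\lambda$ be the projection of the identity component $S_x^\circ$. As a connected Lie subgroup of a simply connected nilpotent group, $T_x$ is Zariski closed.

Choose $b\in\ker\lambda$ at which no Lyapunov functional or weight of $\fl$ outside the line $\R\lambda$ vanishes. Given a generic $a$ with $\lambda(a)<0$, put $L_\pm=L^s_a\cap L^s_{b^{\pm1}}$. Each element of $L^s_a$ decomposes uniquely in $L_-L^\lambda L_+$. The middle component is a polynomial map $\theta:L^s_a\to L^\lambda$.

\begin{lemma}\label{L:triangle}
There is a conull set $X'$ with the following property. If $x,z,z'\in X'$ lie on one stable manifold of $a$, and $t=\Delta_x(z)$, $t'=\Delta_z(z')$, then
\begin{equation}\label{E:defect}
\theta(t)^{-1}\theta(t')^{-1}\theta(t't)\in T_x .
\end{equation}
\end{lemma}

\begin{proof}
Let $a_\pm=b^{\pm1}a^\eps$ with $\eps>0$ small. Along $W^\lambda$ the exponents of $a_\pm$ are $O(\eps)$, while its other negative exponents are bounded away from $0$. The latter define a smooth strong stable foliation of $W^s_{a_\pm}(x)$, transverse to $W^\lambda(x)$ at $x$. The weights of $a_\pm$ on $L^\lambda$ are also $O(\eps)$. Since $\hat\Phi$ is H\"older, two points on one strong leaf therefore have displacements that differ on the left by an element of $L^s_{b^{\pm1}}$. Let $W_\pm(x)$ be the local intersection of $W^s_a(x)$ and $W^s_{a_\pm}(x)$.

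Fix a large $r$. By Lusin's theorem there is a compact set $\mathcal B$ with $\mu(\mathcal B)>2/3$ on which these local manifolds, foliations and coordinates have uniform size and vary continuously in $C^r$, and on which the contraction by $a$ is uniform. We also arrange that for $y\in\mathcal B$ all elements of $S_y$ in a fixed neighborhood of the identity lie in $S_y^\circ$. Let $X'$ consist of the typical points whose forward $a$-orbit visits $\mathcal B$ with frequency $\mu(\mathcal B)$. Below, $n\to\infty$ along times at which $x_n=a^nx$, $z_n=a^nz$ and $a^nz'$ all lie in $\mathcal B$.

For large $n$, the manifolds $W_+(x_n)$ and $W_-(z_n)$ meet transversally inside $W^s_a(x_n)$. Their intersection $I_n$ is $C^r$-close to a disk in $W^\lambda(x_n)$. Sliding along the strong leaves of $a_+$, respectively $a_-$, gives maps $p_+:I_n\to W^\lambda(x_n)$ and $p_-:I_n\to W^\lambda(z_n)$. In coordinates, $\tau_n=p_-p_+^{-1}$ is defined on a fixed ball and tends to the identity in $C^r$. All these objects are equivariant, and $a$ contracts the local stable manifolds. So on each compact set $a^{-n}\tau_na^n$ is independent of $n$ for $n$ large. This defines a diffeomorphism $\tau_{x,z}:W^\lambda(x)\to W^\lambda(z)$.

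By \eqref{E:nf} we have $\tau_{x,z}=\delta_n^{-1}\psi_n\delta_n$, where $\psi_n$ has $C^r$ norm at most $e^{o(n)}$ on a ball of radius $e^{-o(n)}$. For a multi-index $J$ of order at most $r$, the derivative $\partial^J$ of the $i$-th component of $\tau_{x,z}$ is thus at most $e^{n(w_i-w\cdot J)+o(n)}$. It vanishes if $w\cdot J>w_i$. The same holds for the inverse, so $\tau_{x,z}\in\cG$.

For $y\in I_n$ we have $\Delta_{x_n}(y)\in L_+\Delta_{x_n}(p_+y)$ and $\Delta_{z_n}(y)\in L_-\Delta_{z_n}(p_-y)$. Since $L^\lambda$ normalizes $L_\pm$,
\[
\Delta_{x_n}(z_n)=\Delta_{z_n}(y)^{-1}\Delta_{x_n}(y)\in L_-\,\Delta_{z_n}(p_-y)^{-1}\Delta_{x_n}(p_+y)\,L_+ .
\]
Therefore $\Delta_z(\tau_{x,z}v)=\Delta_x(v)\,\theta(\Delta_x(z))^{-1}$ for all $v\in W^\lambda(x)$.

Applying this to the three pairs, we find that $\phi=\tau_{x,z'}^{-1}\tau_{z,z'}\tau_{x,z}$ satisfies
\[
\Delta_x(\phi v)=\Delta_x(v)\,\theta(t)^{-1}\theta(t')^{-1}\theta(t't).
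\]
This gives an element of $S_x$. Its conjugates by $a^n$ lie in $S_{x_n}$ and tend to the identity. They eventually lie in $S_{x_n}^\circ$, so the element itself lies in $S_x^\circ$.
\end{proof}

\begin{lemma}\label{L:dim}
We have $\dim W^\lambda\ge\dim L^\lambda$. If equality holds, then the Lyapunov functionals of $\mu$ in $\lambda$ are the weights of $\fl$ in $\lambda$, with the same multiplicities.
\end{lemma}

\begin{proof}
By Lemma \ref{L:dense}, for almost every $x$ the pairs $(t,t')$ in Lemma \ref{L:triangle} are Zariski dense. So \eqref{E:defect} holds for all $t,t'\in L^s_a$.

Let $\chi\in\lambda$ be a weight, let $\beta\notin\R\lambda$ be a root, and take $X\in\fg_\beta$ and $X'\in\fl_{\chi-\beta}$. Choose a generic $a$ at which $\beta$ and $\chi-\beta$ are both negative. One of $\exp sX$, $\exp sX'$ lies in $L_+$ and the other in $L_-$; call them $t'$ and $t$ respectively. Then $\theta(t)=\theta(t')=e$ and $\theta(t't)=\exp(\pm s^2[X,X']+O(s^3))$. So $[X,X']$ is tangent to $T_x$.

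These brackets span $\fl_\chi$. Indeed, a functional on $\fl_\chi$ that vanishes on all of them is a vector of weight $-\chi$ in $\fl^*$. By \eqref{E:roots} it is killed by $\fg$, so it is zero. We conclude that $T_x=L^\lambda$.

Consequently $\Delta_x$ restricts to a submersion from the orbit $S^\circ_x\cdot x\subset W^\lambda(x)$ onto $L^\lambda$. This proves the inequality. In case of equality the orbit is open and $\Delta_x$ is a local diffeomorphism at $x$. Its derivative measurably conjugates the derivative cocycle along $W^\lambda$ to the adjoint action, so the exponents agree.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:meas}]
Let $\fv_0$ be the zero weight space of $\fv$. The moduli of the eigenvalues of $\rho(\gamma_1)$ are the numbers $e^{\chi(a)}$, for some $a\in A$, where $\chi$ runs over the weights of $\fv$. Hence (ii) gives $\dim\fv_0+\dim\fc\le1$, and
\[
\sum_\lambda\dim W^\lambda\le\dim\fg-\dim\fg_0+\dim M\le1+\sum_\lambda\dim L^\lambda .
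\]
By Lemma \ref{L:dim}, the non-zero Lyapunov functionals of $\mu$ agree with the non-zero weights of $\fl$ outside a single ray $\lambda_0$.

Let $a$ be generic with $\lambda_0(a)<0$. The sum of its positive exponents equals $h_m(a)\le h_\mu(a)$. By (P2), $\mu$ has absolutely continuous conditional measures on $W^u_a$. The group $G\cap L^u_a$ acts smoothly on each unstable manifold. Since translation is continuous in $L^1$, the total variation $\|u_*\mu-\mu\|$ tends to $0$ as $u\to e$ in this group. But $\|u_*\mu-\mu\|=\|(a^{-n}ua^n)_*\mu-\mu\|$ for all $n$, so $u_*\mu=\mu$. Varying $a$, we see that $\mu$ is invariant under $\exp\fg_\beta$ for every root $\beta\notin\lambda_0$. Now apply \eqref{E:roots}.
\end{proof}

\section{Smooth rigidity: Generic fibers}\label{S:generic}

In this section we prove the following.

\begin{theorem}\label{T:generic}
There is a non-empty open invariant set $O\subset Y$ such that $\Phi$ is a $C^2$ submersion on $\Phi^{-1}(O)$.
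\end{theorem}

\subsection{A regularity criterion}
We write $\gamma x$ and $\gamma\xi$ for the actions of $\alpha(\gamma)$ on points and covectors, and $J_\gamma$ for its Jacobian. Let $E\to M$ be a smooth Euclidean vector bundle on which $\Gamma$ acts by smooth bundle automorphisms covering $\alpha$.

\begin{definition}
An open set $\cW\subset M$ is \textbf{$k$-expanding for $E$} if there is a probability measure $p$ on $\Gamma$ such that
\begin{equation}\label{E:gain}
\sum_{\gamma}p(\gamma)\,\mathbf 1_\cW(\gamma x)\,|\gamma v|^2\min(1,|\gamma\xi|)^{2k}J_\gamma(x)=\infty
\end{equation}
for all $x\in\overline\cW$ and all unit vectors $\xi\in T^*_xM$ and $v\in E_x$.
\end{definition}

The next lemma is proved in Appendix \ref{A:reg}.

\begin{lemma}\label{L:Sob}
Let $\cW$ be $k$-expanding for $E$, where $k\geq1$ is an integer. Let $u$ be a continuous section of $E$ such that $\gamma u-u$ lies in the Sobolev space $H^k_{\rm loc}(\Gamma\cW)$ for every $\gamma$. Then $u\in H^k_{\rm loc}(\Gamma\cW)$.
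\end{lemma}

\begin{lemma}\label{L:Phi}
If $\cW$ is $k$-expanding for $M\times\fv$ and $k>r+\frac12\dim M$, then $\Phi$ is $C^r$ on $\Gamma\cW$.
\end{lemma}

\begin{proof}
Write $\Phi(x)=\exp(u(x))\pi(x)$ with $u:M\to\fv$ continuous. Equivariance gives
\[
\exp u(\gamma x)=\exp(\rho(\gamma)u(x))\exp r_\gamma(x)
\]
with $r_\gamma$ smooth. Split $\fv\cong\bigoplus V_i$ invariantly along the lower central series. By the Baker--Campbell--Hausdorff formula, $u_i\circ\alpha(\gamma)-\rho(\gamma)u_i$ is a polynomial in $r_\gamma$ and the $u_j$ with $j<i$. Since $H^k_{\rm loc}$ is an algebra, Lemma \ref{L:Sob} applies inductively. Sobolev embedding finishes the proof.
\end{proof}

\subsection{Absence of contraction}
Fix $a$ in the open positive chamber. Let $U=G\cap L^u_a$ and let $P^-$ be the opposite minimal parabolic subgroup. Let $E$ be a bundle as above and $\hat E\to\hat M$ its suspension, normed using representatives in $(\cD\times K)\times E$. On the projective bundle $\mathbb P\hat E$ put $\varphi([v])=\log(|av|/|v|)$.

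By \eqref{E:int}, $|\varphi|$ is dominated by an integrable function on $G/\Gamma$. Its discontinuities lie over a null subset of $G/\Gamma$. So $\int\varphi$ passes to weak limits of measures whose projections to $G/\Gamma$ are bounded by a fixed multiple of Haar measure. Such families of measures are tight.

\begin{lemma}\label{L:nonneg}
If a probability measure $\nu$ on $\mathbb P\hat E$ is invariant under $a$ and $U$ and projects to $m$, then $\int\varphi\,d\nu\ge0$.
\end{lemma}

\begin{proof}
Suppose the integral is negative. Translation by $A$ changes $\varphi$ by an integrable coboundary, so after averaging we may assume that $\nu$ is $AU$-invariant. Put $\chi(v)=\limsup\frac1n\log|a^nv|$. By \eqref{E:int}, over almost every point of $G/\Gamma$ we have $\chi(pv)=\chi(v)$ for all $p\in P^-$.

The set $\{\chi<0\}$ has positive measure by Birkhoff's theorem. It is $A$-invariant, and $U$-invariant modulo $\nu$ by the Mautner phenomenon. Replace $\nu$ by its normalized restriction to this set, which still projects to $m$ by ergodicity. Its projection $\mu$ to $\hat M$ is $G$-invariant by Theorem \ref{T:meas}.

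Since $P^-U$ is conull in $G$, $\nu$-almost every line lies in the $G$-invariant measurable subbundle
\[
F(x)=\{v\in\hat E_x:\chi(gv)<0\text{ for almost every }g\in G\}.
\]
So $F\ne0$. By Fubini's theorem and the invariance of $\mu$, all exponents of $a$ on $F$ are negative almost everywhere. Then $g\mapsto\int\log|\det(g|_F)|\,d\mu$ is a non-zero homomorphism $G\to\R$, which is impossible.
\end{proof}

By ergodicity there is $y_*\in Y$ such that $G[e,y_*]$ is dense in $\hat Y$.

\begin{lemma}\label{L:prob}
For every $\eps>0$ there is a neighborhood of $y_*$ such that, whenever $\Phi(x)$ lies in it and $v\in E_x$ is a unit vector, the measure of
\[
\cD_n=\{g\in\cD:|\cR(a^n,g)v|\le e^{-\eps n}\}
\]
tends to $0$.
\end{lemma}

\begin{proof}
Suppose that for some $x$ and $v$ the sets $\cD_n$ have measure at least $\delta>0$ for infinitely many $n$. Put $z=[e,\Phi(x)]\in\hat Y$. Let $\sigma$ and $\sigma_n$ be the images, under $g\mapsto g[e,\R v]$, of the normalized Haar measures on $\cD$ and $\cD_n$. Along a subsequence,
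\[
\frac1n\sum_{j<n}a^j_*\sigma\to\nu,\qquad\frac1n\sum_{j<n}a^j_*\sigma_n\to\nu'\le\nu/\delta .
\]
Both limits are $a$-invariant, and $\int\varphi\,d\nu'\le-\eps$. For $u\in U$ we have $\|(a^{-j}ua^j)_*\sigma-\sigma\|\to0$, so $\nu$ is $U$-invariant. By Theorem \ref{T:hom}(b) it projects to $m_z$. By the Mautner phenomenon, $d\nu'/d\nu$ is $U$-invariant and $m_z$ is $a$-ergodic. Hence $\nu'$ is also $U$-invariant and projects to $m_z$.

If this happens for points with $\Phi(x_j)\to y_*$, then a limit of the measures $\nu'_j$ projects to $m$, by Theorem \ref{T:hom}(c). This contradicts Lemma \ref{L:nonneg}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:generic}]
Fix $k>2+\frac12\dim M$. Let $c>0$ be smaller than the value at $a$ of the highest weight of each irreducible summand of $\fv$. If $v\in\fv$ is a unit vector, then for almost every $g$ the vector $\rho(g)v$ has a non-zero component along one of these weights. So $|\rho(\cR(a^n,g))v|\ge e^{cn}$ outside a set of $g\in\cD$ whose measure tends to $0$.

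Apply Lemma \ref{L:prob} to $T^*M$ and to the top exterior power of $TM$, with $\eps=c/(2k+1)$. Let $B$ be an open ball about $y_*$ whose closure lies in both neighborhoods. By Lemma \ref{L:count}, we can choose its radius different from the distance from $y_*$ to every orbit closure. Then the orbit of each $y\in\overline B$ meets $B$. By Theorem \ref{T:hom}(b), the measure of $\{g\in\cD:\alpha_0(\cR(a^n,g))y\in B\}$ has positive lower limit.

Put $\cW=\Phi^{-1}(B)$, and take $x\in\overline\cW$ and unit vectors $\xi$, $v$. For all large $n$, on a set of $g$ of measure bounded below, $\gamma=\cR(a^n,g)$ satisfies
\[
\gamma x\in\cW,\qquad|\rho(\gamma)v|^2\min(1,|\gamma\xi|)^{2k}J_\gamma(x)\ge e^{cn}.
\]
Let $p_n$ be the distribution of $\cR(a^n,\cdot)$. Then \eqref{E:gain} holds with $p$ proportional to $\sum n^{-2}p_n$. By Lemma \ref{L:Phi}, $\Phi$ is $C^2$ over $\Gamma B$. As $\dim M-\dim Y\le1$, Sard's theorem applies. We take for $O$ the set of regular values in $\Gamma B$, which is open because $M$ is compact.
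\end{proof}

\section{Smooth rigidity: Existence of a fibered structure}\label{S:fib}

We now use the partially hyperbolic element $f=\alpha(\gamma_0)$.

\begin{theorem}\label{T:sub}
The map $\Phi$ is a $C^{1+\text{H\"older}}$ submersion on all of $M$.
\end{theorem}

Put $M_O=\Phi^{-1}(O)$. Call $x\in M_O$ \textbf{good} if $\Phi(x)$ is forward and backward recurrent under $\alpha_0(\gamma_0)$. Good points are dense in $M_O$. At the recurrence times, the whole fiber of a good point lies in a fixed compact subset of $M_O$.

\begin{lemma}\label{L:split}
There is a splitting $\fv=V^s\oplus V^c\oplus V^u$ into sums of generalized eigenspaces of $\rho(\gamma_0)$, with $V^s$ and $V^u$ subalgebras, such that $\ker D\Phi\subset E^c$ and $D\Phi(E^\sigma)=V^\sigma$ on $M_O$. If $x$ is good, then $W^s(x)\cup W^u(x)\subset M_O$.
\end{lemma}

\begin{proof}
Let $x$ be good. The last claim follows from recurrence, since $M_O$ is open and invariant. If $\fc\ne0$, then the fiber of $x$ is a compact $1$-manifold whose iterates have bounded length at the recurrence times. So its tangent lines have no component in $E^u$ or $E^s$. Thus $\ker D_x\Phi\subset E^c$, and $\fv$ is the direct sum of the spaces $V^\sigma_x=D_x\Phi(E^\sigma)$.

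Evaluate the domination inequalities at forward recurrence times. They show that under $\rho(\gamma_0)$ every non-zero vector of $V^u_x$ has a strictly larger exponent than every vector of $V^s_x\oplus V^c_x$. Likewise every non-zero vector of $V^c_x\oplus V^u_x$ has a strictly larger exponent than every vector of $V^s_x$. So $V^s_x$ and $V^s_x\oplus V^c_x$ belong to the filtration of $\fv$ by exponents, and they are determined by their dimensions. Backward times give the same for $V^u_x$ and $V^c_x\oplus V^u_x$.

Hence the $V^\sigma_x$ do not depend on $x$, and the claims extend to $M_O$ by continuity. The space $V^u$ corresponds to all eigenvalues with modulus above a threshold greater than $1$, so it is a subalgebra. The same argument applies to $V^s$.
\end{proof}

Let $P(x)$ be the projection onto $E^s\oplus E^u$ along $E^c$, and $P_\gamma(x)$ the corresponding projection for $\alpha(\gamma\gamma_0\gamma^{-1})$. Let $\Pi$ be the projection onto $V^s\oplus V^u$ along $V^c$, and put $\Pi_\gamma=\rho(\gamma)\Pi\rho(\gamma)^{-1}$. On $M_O$, the map $P_\gamma$ kills $\ker D\Phi$ and $D\Phi\circ P_\gamma=\Pi_\gamma\circ D\Phi$.

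\begin{lemma}\label{L:span}
The bundle $\ker D\Phi$ extends to a H\"older bundle $E^0$ on $\overline{M_O}$. If $\rho(\Sigma)$ is Zariski dense in $\rho(\Gamma)$, then at every point of $\overline{M_O}$ the spaces $\im P_\gamma$, $\gamma\in\Sigma$, together with $E^0$ span $TM$.
\end{lemma}

\begin{proof}
The span of the $\Pi_\gamma$, $\gamma\in\Sigma$, is a $\hat G$-submodule of ${\rm End}(\fv)$ containing $\Pi$. So it contains the $\hat G$-invariant component $\Pi_0$ of $\Pi$, say $\Pi_0=\sum c_\gamma\Pi_\gamma$.

Let $V\subset\fv$ be an irreducible submodule. It is preserved by $\Pi$, which is a polynomial in $\rho(\gamma_0)$, and hence by $\Pi_0$. Since $\dim V\ge n(G)>\dim V^c$, we have ${\rm tr}(\Pi_0|_V)={\rm tr}(\Pi|_V)>0$. By Schur's lemma $\Pi_0$ is invertible.

Put $Q(x)=\sum c_\gamma P_\gamma(x)$. On $M_O$, and so on its closure, the characteristic polynomial of $Q(x)$ is $t^{\dim\fc}\det(t-\Pi_0)$. As $\dim\fc\le1$, the kernel of $Q(x)$ has dimension $\dim\fc$ and is complementary to its image. Take $E^0=\ker Q$.
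\end{proof}

\begin{lemma}\label{L:densefib}
We have $\overline{M_O}=M$. The map $\Phi$ sends each leaf of $\alpha(\gamma)W^\sigma$, $\sigma=s,u$, into an orbit of $\exp\rho(\gamma)V^\sigma$. If $\fc\ne0$, then each point lies on a complete curve tangent to $E^0$ on which $\Phi$ is constant.
\end{lemma}

\begin{proof}
Take limits of leaves through good points, and limits of fibers parametrized by arc length. This shows that through each point of $\overline{M_O}$ there pass leaves and curves as in the statement, and that they lie in $\overline{M_O}$. Suppose $z\notin\overline{M_O}$, and let $x\in\overline{M_O}$ be nearest to $z$. A minimizing geodesic from $x$ to $z$ is orthogonal to all these leaves and curves. This contradicts Lemma \ref{L:span}.
\end{proof}

The constraints in Lemma \ref{L:densefib} form an elliptic system. We use the following lemma, proved in Appendix \ref{A:reg}.

\begin{lemma}\label{L:ell}
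Let $\psi$ be a H\"older map from a neighborhood of $0\in\R^n$ to $\R^d$. Let $X_j$ be finitely many H\"older vector fields, and $F_j$ smooth functions on $\R^d$. Assume that through each point passes a maximal integral curve of $X_j$ on which $F_j\circ\psi$ is constant. Assume also that for every covector $\xi\ne0$ and every non-zero $v\in\R^d$ there is $j$ with $\xi(X_j(0))\ne0$ and $d_{\psi(0)}F_j(v)\ne0$. Then $\psi$ is $C^{1+\text{H\"older}}$ near $0$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{T:sub}]
Fix $x\in M$ and non-zero $\xi\in T^*_xM$, $v\in\fv$. Neither $V^s$ nor $V^u$ contains a non-zero submodule, because $\Gamma$ acts on each submodule with determinant $1$. Since $\hat G$ is connected, the set
\[
\Sigma=\{\gamma:v\notin\rho(\gamma)V^s\cup\rho(\gamma)V^u\}
\]
has Zariski dense image. By Lemma \ref{L:span}, $\xi$ is non-zero on $E^0$, or on $D\alpha(\gamma)E^\sigma$ for some $\gamma\in\Sigma$ and $\sigma\in\{s,u\}$.

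Let $X$ be a local H\"older section of that bundle with $\xi(X)\ne0$. In the first case, let $F$ be any local function on $Y$ with $dF(v)\ne0$. In the second case, take such an $F$ that is constant on local orbits of $\exp\rho(\gamma)V^\sigma$. By compactness, finitely many pairs $(X,F)$ serve for all $(\xi,v)$. Lemmas \ref{L:densefib} and \ref{L:ell} show that $\Phi$ is $C^{1+\text{H\"older}}$.

Let $J$ be the absolute value of the Jacobian of $D\Phi:TM/E^0\to\fv$. Let $j$ be that of $Df$ on $TM/E^0$, a positive H\"older function. Then $J(fx)j(x)=J(x)$. If $x$ is good and $z\in W^u_{\rm loc}(x)$, then $J(f^{-n}z)/J(f^{-n}x)\to1$ along the backward recurrence times. By bounded distortion,
\[
C^{-1}J(x)\le J(z)\le CJ(x)
\]
with $C$ uniform. By density this holds for every $x\in M$, and likewise along $W^s$. So the critical set $\{J=0\}$, being $\Gamma$-invariant, is saturated by all the foliations $\alpha(\gamma)W^s$ and $\alpha(\gamma)W^u$.

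Suppose the critical set is non-empty. There are compact fibers in $M_O$ at arbitrarily small positive distance from it. A shortest geodesic from the critical set to such a fiber is orthogonal to every $\im P_\gamma$ at one end and to $E^0$ at the other. In the limit we obtain a unit vector orthogonal to all of these spaces, contradicting Lemma \ref{L:span}.
\end{proof}

\section{Smooth rigidity: The center direction}\label{S:center}

We return to the original lattice $\Gamma$, and denote by $\Gamma'$ the finite index subgroup used above. The submersion $\Phi$ is $\Gamma$-equivariant and surjective on fundamental groups, so its fibers are connected. It is a diffeomorphism if $\fc=0$. Otherwise it is a circle bundle, orientable because $\fc$ is central. Put $f_1=\alpha(\gamma_1)$, with $\gamma_1\in\Gamma'$.

\begin{lemma}\label{L:subexp}
Assume $\fc\ne0$. Then points with finite $\Gamma$-orbit are dense in $M$, and $\frac1n\log\|Df_1^n|_{E^0}\|\to0$ uniformly. Consequently there is a continuous $f_1$-invariant splitting $TM=E^s_1\oplus E^0\oplus E^u_1$ lifting the hyperbolic splitting of $\rho(\gamma_1)$.
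\end{lemma}

\begin{proof}
By (ii), $\rho(\gamma_1)$ is hyperbolic. By Lemma \ref{L:finite}, after a change of base point a finite index subgroup acts on $Y$ by automorphisms. The rational points of $Y$ are dense, have finite $\Gamma$-orbits, and include all periodic points of $\alpha_0(\gamma_1)$. By Theorem \ref{T:Ghys}, the fiber over a rational point is fixed pointwise by a finite index subgroup. This proves the first claim, and shows that $f_1$ has no hyperbolic periodic point.

An ergodic $f_1$-invariant measure with non-zero exponent along $E^0$ would be hyperbolic. By Katok's theorem \cite{Ka}, it would produce a hyperbolic periodic point. So this exponent vanishes for all invariant measures, which gives uniform convergence. The splitting then follows from the usual cone criterion.
\end{proof}

\begin{lemma}\label{L:smooth}
The map $\Phi$ is $C^\infty$. Moreover, if $\fc\neq0$, then $M$ is $k$-expanding for $\fv^*\otimes E^0$ for every $k$.
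\end{lemma}

\begin{proof}
Let $v\in\fv$ and $\xi\in T^*_xM$ be unit vectors. On every non-zero $\Gamma'$-submodule of $\fv$, the map $\rho(\gamma_1)$ has determinant $1$ and at most one eigenvalue of modulus $1$. Such a submodule has dimension at least $3$, so $\rho(\gamma_1)$ has both expanding and contracting eigenvalues on it. By Zariski density, there is therefore $\gamma\in\Gamma'$ such that $|\rho(\gamma_1^n\gamma)v|$ grows exponentially both as $n\to+\infty$ and as $n\to-\infty$.

The tangent bundle has a continuous $f_1$-invariant splitting into contracted, subexponential and expanded parts. This is Lemma \ref{L:subexp} if $\fc\ne0$, and follows from the $C^1$ conjugacy if $\fc=0$. So $|\gamma_1^n\gamma\xi|\ge e^{-o(|n|)}$ in at least one time direction. The Jacobian of $f_1^n$ is subexponential. Hence \eqref{E:gain} holds with $\cW=M$ and every $k$, for any $p$ with $p(\gamma_1^n\gamma)\ge c_\gamma/(1+n^2)$, $c_\gamma>0$, for all $\gamma$ and $n$. By Lemma \ref{L:Phi}, $\Phi$ is smooth. So $E^0$ is smooth, and the same argument applies to $\fv^*\otimes E^0$.
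\end{proof}

\begin{lemma}\label{L:conn}
If $\fc\ne0$, then $E^s_1\oplus E^u_1$ is a smooth $\Gamma$-invariant complement to $E^0$.
\end{lemma}

\begin{proof}
Let $x$ have finite orbit. A finite index subgroup fixing its fiber pointwise acts on $T_xM$ with trivial submodule $E^0$ and unbounded quotient $\fv$. So there is a unique invariant complement to $E^0$, and it does not depend on the subgroup. It is invariant under a power of $f_1$, so it equals $E^s_1\oplus E^u_1$. Thus this distribution is $\Gamma$-invariant on a dense set, and hence everywhere.

It differs from a fixed smooth complement by a continuous section $u$ of $\fv^*\otimes E^0$, and $\gamma u-u$ is smooth for every $\gamma$. By Lemmas \ref{L:Sob} and \ref{L:smooth}, $u$ is smooth.
\end{proof}

For $v\in\fv$, let $X_v$ be the lift to $E^s_1\oplus E^u_1$ of the corresponding vector field on $Y$. Then $\alpha(\gamma)_*X_v=X_{\rho(\gamma)v}$.

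\begin{lemma}\label{L:Z}
If $\fc\ne0$, there is a nowhere vanishing smooth section $Z$ of $E^0$ such that $\R Z$ is $\Gamma$-invariant, $[X_v,Z]=0$, and the $X_v$ together with $Z$ span a Lie algebra that is a central extension of $\fv$.
\end{lemma}

\begin{proof}
Let $\Omega(v,w)$ be the vertical part of $[X_v,X_w]$, that is, the curvature. At a point with finite orbit, $\Omega$ is invariant under a finite index subgroup, and so lies in $(\Lambda^2\fv^*)^{\hat G}\otimes E^0$. By density, $\Omega=\sum\omega_i\otimes Z_i$, where $(\omega_i)$ is a basis of $(\Lambda^2\fv^*)^{\hat G}$ and the $Z_i$ are $\Gamma'$-invariant vertical fields. At points with finite orbit, $v\mapsto[X_v,Z_i]$ is an invariant functional on $\fv$, so it vanishes. Hence $[X_v,Z_i]=0$ everywhere, and parallel transport preserves each $Z_i$.

The set $M_0=\{\Omega=0\}$ is therefore invariant under parallel transport. On $M_0$, transport depends only on the homotopy class of the path. Take a fiber fixed pointwise by a finite index subgroup $\Gamma''$. On its intersection with $M_0$, a loop and its images under $\Gamma''$ have the same holonomy. So the holonomy group on $M_0$ is a quotient of $\pi_1(Y)$ on which $\Gamma''$ acts trivially. As $V_1$ is unbounded, this nilpotent group has finite abelianization. Thus it is finite.

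\textbf{Case $\Omega=0$.} The horizontal distribution is integrable. Its holonomy is a finite group of orientation preserving circle diffeomorphisms, so it acts freely and the leaf space is a circle. By Theorem \ref{T:Ghys}, $\Gamma$ preserves a smooth metric on this circle. Let $Z$ be the vertical lift of a unit vector field.

\textbf{Case $\Omega\ne0$.} Say $Z_1\not\equiv0$, and let $\mathcal U$ be a component of $\{Z_1\ne0\}$. It is invariant under parallel transport. On $\mathcal U$ write $Z_i=c_iZ_1$. The functions $c_i$ are killed by all $X_v$, hence by their brackets, hence by $Z_1$. So they are constant, and $\Omega=\omega\otimes Z_1$ on $\mathcal U$ for a non-zero invariant $\omega$. If $\mathcal U=M$, take $Z=Z_1$. The line $\R Z$ is $\Gamma$-invariant because $\Omega$ is.

Suppose $\mathcal U\ne M$. Then $\mathcal U$ meets each fiber in a union of open intervals with endpoints in $M_0$. Since the holonomy on $M_0$ is finite, these intervals are parametrized by a finite cover $Y_1$ of $Y$. The flow of $Z_1$ makes $\mathcal U\to Y_1$ a principal $\R$-bundle with a connection of curvature $\omega$. So $\omega$ is exact on $Y_1$. By Nomizu's theorem \cite{No}, $\omega$ lies in the image of the equivariant map $d:\fv^*\to\Lambda^2\fv^*$. This image contains no non-zero invariant vector, a contradiction.
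\end{proof}

\begin{proof}[Proof of Theorem \ref{T:main}]
If $\fc=0$, then $\Phi$ is a smooth conjugacy to $\alpha_0$, by Theorem \ref{T:sub} and Lemma \ref{L:smooth}. If $\fc\ne0$, then Lemma \ref{L:Z} gives a nilpotent Lie algebra of vector fields that trivializes $TM$ and is normalized by $\alpha(\Gamma)$. Integrating it identifies $M$ with a nilmanifold $N'/\Lambda'$ on which $\Gamma$ acts by affine maps.

In both cases there is a finite orbit, by Lemmas \ref{L:finite} and \ref{L:subexp}. We take the base point on it, so that its stabilizer acts by automorphisms. Since the fundamental group is $\Lambda$, Malcev's rigidity theorem identifies the resulting nilmanifold with $N/\Lambda$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:iff}]
Suppose the linear part of $f$ has at most one eigenvalue of modulus $1$. If $N$ is abelian, every vector is central. If $\dim[N,N]=1$, the linear part acts by $\pm1$ on the central line $[\fn,\fn]$. In either case (ii) holds, and Theorem \ref{T:main} applies.

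Conversely, let $f$ be affine. Its derivative has the same eigenvalues as its linear part. The generalized eigenvectors of modulus $1$ grow subexponentially in both time directions, so they lie in the line $E^c$.
\end{proof}

\appendix

\section{Two regularity lemmas}\label{A:reg}

\begin{proof}[Proof of Lemma \ref{L:Sob}]
We show that $u\in H^{s-1/2}_{\rm loc}(\Gamma\cW)$ implies $u\in H^s_{\rm loc}(\Gamma\cW)$ for $\frac12\le s\le k$. Since $\gamma u-u\in H^k_{\rm loc}$, it suffices to prove the conclusion near a given compact subset of $\cW$.

By \eqref{E:gain} and compactness, there are a finite set $F\subset\Gamma$ and a cutoff $\chi\in C^\infty_c(\cW)$, with $0\le\chi\le1$ and $\chi=1$ near the given set, such that
\begin{equation}\label{E:two}
\sum_{\gamma\in F}p(\gamma)\chi(\gamma x)^2|\gamma v|^2\min(1,|\gamma\xi|)^{2k}J_\gamma(x)\ge2
\end{equation}
for $x\in\overline\cW$ and unit $\xi$, $v$. Let $w=\chi'u$, where $\chi'\in C_c^\infty(\Gamma\cW)$ equals $1$ on $\supp\chi$ and on $\gamma^{-1}\supp\chi$ for $\gamma\in F$.

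For $0<\eps\le1$ let $D_\eps=(1+\nabla^*\nabla)^{s/2}(1+\eps^2\nabla^*\nabla)^{-1/4}$. This is a bounded family of pseudodifferential operators of order $s$, with symbols
\[
m_\eps(\xi)=(1+|\xi|^2)^{s/2}(1+\eps^2|\xi|^2)^{-1/4}.
\]
The derivative of $\log m_\eps$ with respect to $\log|\xi|$ lies in $[0,k]$. So $m_\eps(\xi')\ge\min(1,|\xi'|/|\xi|)^km_\eps(\xi)$. Consider
\[
B_\eps=\sum_{\gamma\in F}p(\gamma)\,\gamma^*\chi D_\eps^2\chi\gamma-2\chi D_\eps^2\chi ,
\]
where $\gamma^*$ is the $L^2$-adjoint of the action of $\gamma$ on sections. This is a bounded family of order $2s$. Modulo a bounded family of order $2s-1$, its symbol is the quadratic form
\[
v\mapsto\sum_{\gamma\in F}p(\gamma)\chi(\gamma x)^2m_\eps(\gamma\xi)^2J_\gamma(x)|\gamma v|^2-2\chi(x)^2m_\eps(\xi)^2|v|^2 ,
\]
which is non-negative by \eqref{E:two}. The sharp G\aa rding inequality for systems \cite[Section 18.1]{Ho} gives $\langle B_\eps w,w\rangle\ge-C\|w\|^2_{H^{s-1/2}}$, uniformly in $\eps$.

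Put $N_\eps=\|D_\eps\chi u\|_{L^2}$, which is finite. Since $\chi\cdot\gamma w-\chi u\in H^k$, we have $\|D_\eps(\chi\cdot\gamma w)\|_{L^2}\le N_\eps+C$. Therefore $2N_\eps^2\le(N_\eps+C)^2+C$. So $N_\eps$ stays bounded as $\eps\to0$, and $\chi u\in H^s$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{L:ell}]
Define $(\mathcal Lu)_j(x)=d_{\psi(x)}F_j\big(D_xu(X_j(x))\big)$. This first order linear operator has H\"older coefficients and injective symbol near $0$. So $\mathcal L^*\mathcal L$ is a divergence form system satisfying the Legendre--Hadamard condition. We use its interior $L^p$ and Schauder estimates \cite[Chapters 5 and 7]{GM}. They say that $\|u\|_{W^{1,p}}\le C(\|\mathcal Lu\|_{L^p}+\|u\|_{L^p})$, with the left side taken on a smaller ball, and that $W^{1,2}$ solutions of $\mathcal Lu=0$ are $C^{1+\text{H\"older}}$.

Let the $X_j$ be $\theta$-H\"older and let $\psi$ be $\kappa$-H\"older, with $0<\theta,\kappa<1$. Take $|y-x|\le r$ and $0<t\le r$. The integral curve from $y$ is, at time $t$, within $Ctr^\theta$ of $y+tX_j(x)$. Using this, and linearizing $F_j$ at $\psi(x)$, we get
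\[
\big|d_{\psi(x)}F_j\big(\psi(y+tX_j(x))-\psi(y)\big)\big|\le Ct^\kappa r^{\theta\kappa}.
\]
Let $\psi_r$ be the mollification of $\psi$ at scale $r$, so that $|D^2\psi_r|\le Cr^{\kappa-2}$. Average the last inequality over $y$ and apply Taylor's formula, with $t=r^{1+\delta}$ and $\delta=\theta\kappa/2$. This gives
\[
|\mathcal L\psi_r|\le C(t^{\kappa-1}r^{\theta\kappa}+tr^{\kappa-2})\le Cr^{\kappa+\delta-1}.
\]
Hence $\|\psi_r\|_{W^{1,p}}\le C_p(1+r^{\kappa+\delta-1})$ near $0$, for every $2\le p<\infty$.

If $\kappa+\delta<1$, Morrey's inequality gives
\[
|\psi(x)-\psi(y)|\le Cr^\kappa+C_pr^{\kappa+\delta-1}|x-y|^{1-n/p}.
\]
Choose $r^{1-\delta}=|x-y|^{1-n/p}$ and $p$ large. We find that $\psi$ is $\kappa(1+\delta)$-H\"older near $0$. After finitely many such steps $\kappa+\delta\ge1$, and then $\psi\in W^{1,p}$ for all $p<\infty$. So $\psi$ is differentiable almost everywhere, and $\mathcal L\psi=0$ at the points of differentiability. The Schauder estimate finishes the proof.
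\end{proof}

\section{The bound on the center dimension}

The action on $\T^n$ used below is one of those constructed by Fisher and Melnick \cite{FMe}, building on the blow-ups of Katok and Lewis \cite{KL}.

\begin{proof}[Proof of Theorem \ref{T:sharp}]
Let $\phi_t$ be the flow of a smooth vector field on $(-1,\infty)$ that equals $r\partial_r$ near $[0,\infty)$ and $(r+1)\partial_r$ near $-1$. Then
\[
\gamma(\theta,r)=\big(\gamma\theta/|\gamma\theta|,\ \phi_{\log|\gamma\theta|}(r)\big)
\]
is an action of $\SL(n,\Z)$ on $S^{n-1}\times(-1,\infty)$. Near $r=-1$ it is the linear action with polar radius $r+1$, so it extends smoothly over a center point. On $\{r>0\}$ it is the linear action on $\R^n\setminus\{0\}$. We can therefore replace the origin of the standard action on $\T^n$ by the invariant ball $\{r\le0\}$. The result is a smooth action $\beta$ on $\T^n$ with the standard linear parts.

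Let $(\gamma,\gamma')$ act on $\T^n\times\T^n$ by $\gamma\times\beta(\gamma')$, and let $\gamma$ be a hyperbolic matrix. The element $(\gamma,e)$ is linear, QI and partially hyperbolic, with $n$-dimensional center. The element $(\gamma,\gamma)$ has hyperbolic linear part, so (ii) holds. It preserves the product of $\T^n$ with a closed ball, so it is not transitive. Every affine map of a torus with hyperbolic linear part is transitive, so the action is not topologically conjugate to an affine one.
\end{proof}

\end{document}
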